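# A polynomial-time approximation algorithm for Prony's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm for least-squares fitting of arbitrary data by sums of complex exponentials, with a worst-case approximation ratio. Compared with the best fit of order $k$, the error is within a factor $O(\sqrt{k\log 2k})$ at the same order, $3/2$ at order $4k$, and $1+\varepsilon$ at order $O(k/\varepsilon)$. Nothing is assumed about separation, damping, conditioning or noise. The same method gives guarantees for least-squares rational approximation. As a consequence, a noisy spectrally sparse signal of length $N$ can be recovered, as a signal of order $O(k)$, from $k\,\mathrm{polylog}\,N$ entries in time $\mathrm{poly}(k,\log N)$.

## 1. Introduction

Identify $q\in\mathbb C^{s+1}$ with the polynomial $\sum_j q_jz^j$. A signal $x\in\mathbb C^N$ has *order at most $s$* if some $q\neq0$ satisfies
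$$\sum_{j=0}^s q_jx_{t+j}=0\qquad(0\le t<N-s).\tag{1}$$
The set $\mathcal E_s$ of such signals is the closure of the set of exponential sums $x_t=\sum_{j=1}^s c_jz_j^t$ with $c_j,z_j\in\mathbb C$ (see §2.5). For data $y\in\mathbb C^N$, put
$$\mathrm{OPT}_k(y)=\min_{x\in\mathcal E_k}\|y-x\|_2 .$$
This is the least-squares form of Prony's problem, also known as Hankel structured low-rank approximation. It is maximum-likelihood estimation under white Gaussian noise. Spectral compressed sensing asks for such a fit from few measurements of $y$.

### Previous results

**Fitting.** The objective has many local minima [9]. The standard methods for it and for its rational counterpart, such as IQML, Sanathanan–Koerner and AAA [12–14], have no known worst-case approximation ratio. Guarantees for subspace methods depend on separation or conditioning; see [10]. Cifuentes's semidefinite relaxation [8] is exact in a low-noise regime. The Adamyan–Arov–Krein theorem [11] solves a different problem, for infinite Hankel matrices in operator norm. To our knowledge, no polynomial-time algorithm was known to achieve even a $\mathrm{poly}(N)$ ratio at order $k$.

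**Spectral compressed sensing.** Hankel completion guarantees assume incoherence [2]. For Gaussian measurements, nuclear norm minimization needs $O(k\log^2N)$ measurements [3]. The quadratically convergent algorithm of Wu, Cai, Xu and Yang [1] needs $O(\kappa^2k\log k\log^2N)$, where $\kappa$ is the condition number of the Hankel matrix. This is unbounded as frequencies approach each other. These methods take time at least $N$, and under noise the signal they output need not have small order.

**Recovery without a frequency gap.** For undamped signals in continuous time, Chen, Kane, Price and Song [4] gave the first efficient algorithm, with $\mathrm{poly}(k)$ output frequencies. This was reduced to $\tilde O(k^4)$ in [5]. Liu, Li and Moitra [7] obtained $\tilde O(k)$ frequencies for bounded amplitudes on a smaller interval, and left better sparsity open. Cai, Chen, Shao and Wang [6] recently reached $\tilde O(k)$ samples and time at constant relative accuracy, with an output that is sparse in a Haar–Fourier basis. To output $k$ frequencies they need time $\tilde O(k)^{O(k)}$.

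### New results

Throughout, $C$ denotes an absolute constant that may change between occurrences. We count exact arithmetic operations, comparisons, elementary function evaluations and random draws at unit cost. Define
$$\Gamma_s(y)=\min_{0\le k\le s}\ \frac{s+1}{s+1-k}\,\mathrm{OPT}_k(y)^2 .$$

**Theorem 1 (exponential fitting).** Let $1\le s<N/2$ and $0<\varepsilon\le1$. For every $y\in\mathbb C^N$, in $O(\varepsilon^{-1}Ns^3\log N)$ operations one can compute:

(a) deterministically, $x\in\mathcal E_{2s}$ with $\|y-x\|^2\le(1+\varepsilon)\,\Gamma_s(y)$;

(b) with probability at least $0.99$, $x\in\mathcal E_s$ with $\|y-x\|^2\le C\log(2s)\,\Gamma_s(y)$.

In particular:

| Output order | Bound on error $/\ \mathrm{OPT}_k$ | Choice |
|---|---|---|
| $k$ | $O(\sqrt{k\log 2k})$ | (b), $s=k$ |
| $2k$ | $O(\sqrt{\log 2k})$ | (b), $s=2k$ |
| $4k$ | $3/2$ | (a), $s=2k$, $\varepsilon=1/8$ |
| $O(k/\varepsilon)$ | $1+\varepsilon$ | (a), $s=k+\lceil k/\varepsilon\rceil$ |

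Theorem 1 follows from a result on rational functions. Fix $0<\Delta\le1$, nodes $w_1,\dots,w_N$ in the closed unit disc at pairwise distance at least $\Delta$, and weights $d_i\in[\Delta,1]$. Let $\mathcal R_s\subset\mathbb C^N$ be the closure of
$$\big\{(d_i\,p(w_i)/q(w_i))_i:\ \deg p<s,\ \deg q\le s,\ q(w_i)\ne0\text{ for all }i\big\}.$$

**Theorem 2 (rational fitting).** Replace $\mathcal E$ by $\mathcal R$ in Theorem 1 and in the definition of $\mathrm{OPT}_k$, and allow $\mathrm{poly}(N,\log(1/\Delta),1/\varepsilon)$ operations. Then (a) and (b) hold if the nodes lie on the unit circle or on the real line. For arbitrary nodes, (b) holds with $\log N$ in place of $\log(2s)$.

The fit can also be found without reading most of the data.

**Theorem 3 (sublinear recovery).** Let $1\le k<N/4$, $0<\delta<1/2$ and $\ell=\log(N/\delta)$. A randomized algorithm reads $O(k\ell^4\log\ell)$ nonadaptively chosen entries of an arbitrary $y\in\mathbb C^N$. With probability at least $0.95$ it outputs:

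(i) in time $O(k\ell^5\log\ell)$, a piecewise trigonometric polynomial $\tilde y$ with $\|y-\tilde y\|\le C\,\mathrm{OPT}_k(y)+\delta\|y\|$;

(ii) in time $\mathrm{poly}(k,\ell)$, a signal $x\in\mathcal E_{4k}$ with the same error bound;

(iii) in time $\mathrm{poly}(k,\ell)$, a signal $x\in\mathcal E_k$ with $\|y-x\|\le C\sqrt{k\log 2k}\,\mathrm{OPT}_k(y)+\delta\|y\|$.

In (ii) and (iii), $x$ is specified by a recurrence and its first and last $4k$ entries.

Finally, we treat the continuous-time sampling model of [4–7], with damping allowed. An *exponential polynomial of order $r$* is a solution of a homogeneous linear differential equation of order $r$ with constant coefficients.

**Theorem 4 (continuous time).** Let $x(t)=\sum_{j=1}^kc_je^{\lambda_jt}$, where $\lambda_j\in\mathbb C$ and $|\lambda_j|\le F$ for a known $F\ge1$. Let $y=x+g$ with $g\in L^2[0,1]$, and let $0<\delta<1/2$. From $k\,\mathrm{polylog}(kF/\delta)$ nonadaptive samples of $y$ one can find, with probability at least $0.9$, an exponential polynomial $f$ of order at most $4k$ with
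$$\|f-x\|_{L^2[0,1]}\le C\|g\|_{L^2[0,1]}+\delta\|x\|_{L^2[0,1]}.$$
Order at most $k$ is achieved with $C\sqrt{k\log 2k}$ in place of $C$. The cost is $\mathrm{poly}(k,\log(F/\delta))$ operations and the factorization of one polynomial of degree at most $4k$.

**What is not proved.** The output may have damped or growing terms even if the true signal is undamped. Whether a constant ratio is achievable at order exactly $k$ remains open. We do not analyze floating-point error.

**Method.** To each positive definite matrix $X$ we attach a rescaling $M_X$ of the Hankel matrix of $y$. The trailing singular values of $M_X$ bound $\mathrm{OPT}_k$ from below. Conversely, $X$ can be rounded to a fit with error about $\|M_X\|_F$. The two bounds are close when all singular values of $M_X$ are equal, and a nonlinear power iteration finds an $X$ that is almost as good.

The iteration is a matrix-valued relative of [12, 13]. Gaussian rounding is standard in semidefinite optimization [18]. The Fourier link between exponential sums and rational functions is used in [17].

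## 2. Proof of Theorems 1 and 2

### 2.1 Setup

We work in the setting of Theorem 2. Let
$$\mathcal P=\{(d_ip(w_i))_i:\deg p<s\}.$$
Let $R$ be an $(N-s)\times N$ matrix with orthonormal rows and kernel $\mathcal P$. For $q\in\mathbb C^{s+1}$ put $D_q=\mathrm{diag}(q(w_i))$ and $T_q=RD_q$.

**Lemma 1.** $T_qT_q^*\succeq\beta\|q\|^2I$, where $\beta=N^{-1}(\Delta/5)^{4s}$.

*Proof.* Let $\|q\|=1$ and write $q=c\prod_j(z-\zeta_j)$. Then $|c|\prod_j(1+|\zeta_j|)\ge1$. Choose a set $S$ of $s$ nodes that contains every node at distance less than $\Delta/2$ from a root. For $i\notin S$ we have $|w_i-\zeta_j|\ge\frac\Delta6(1+|\zeta_j|)$, as one checks separately for $|\zeta_j|\le2$ and $|\zeta_j|>2$. Hence $|q(w_i)|\ge(\Delta/6)^s$.

Given a unit vector $b\in\mathbb C^{N-s}$, put $u=R^*b$. Let $\pi\in\mathcal P$ agree with $u$ on $S$. Lagrange's formula gives
$$|u_i-\pi_i|\le1+s\Delta^{-1}(2/\Delta)^{s-1}\le(4/\Delta)^s.$$
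Set $e_i=(u_i-\pi_i)/q(w_i)$ off $S$ and $e_i=0$ on $S$. Then $T_qe=b$ and $\|e\|\le\sqrt N(5/\Delta)^{2s}$. ∎

Thus $\ker T_q$ has dimension $s$ and depends continuously on $q\ne0$. If $q$ vanishes at no node, then $\ker T_q=D_q^{-1}\mathcal P$. By density of such $q$ and compactness of the unit sphere,
$$\mathcal R_s=\bigcup_{q\neq0}\ker T_q.\tag{2}$$

Define the $(N-s)\times(s+1)$ matrix $H(y)$ by $H(y)q=T_qy$. It is linear in $y$, and
$$\operatorname{rank}H(x)\le k\quad\text{for }x\in\mathcal R_k,\ k\le s.\tag{3}$$
Indeed, if $x$ has denominator $q$ of degree at most $k$, then $\ker H(x)$ contains $qa$ whenever $\deg a\le s-k$. The rank bound passes to limits.

From now on $H=H(y)$. If $H$ has a nonzero kernel, then $y\in\mathcal R_s$ and we output $y$. So assume that $H$ is injective.

For a positive semidefinite matrix $X$ of size $s+1$, define
$$v_X(w)=\sum_{j,l}X_{jl}w^j\bar w^{\,l},\qquad V_X=\mathrm{diag}(v_X(w_i)),\qquad \mathcal T(X)=RV_XR^*.$$
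These are linear in $X$. Factor $X=QQ^*$, where $Q$ has columns $q_0,\dots,q_s$, now denoting polynomials. Then $v_X=\sum_a|q_a|^2$ and $\mathcal T(X)=\sum_aT_{q_a}T_{q_a}^*$. By Lemma 1 and $|w_i|\le1$,
$$\mathcal T(X)\succeq\beta\,(\operatorname{tr}X)\,I,\qquad \mathcal T(I)\preceq(s+1)I.\tag{4}$$

### 2.2 A family of lower bounds

For $X\succ0$ the function $v_X$ is positive everywhere. Put
$$M_X(y)=\mathcal T(X)^{-1/2}H(y)\,Q .$$
Its singular values $\sigma_1\ge\dots\ge\sigma_{s+1}$ do not depend on the choice of $Q$.

**Lemma 2.** For all $X\succ0$ and $k\le s$,
$$\sum_{j>k}\sigma_j(M_X(y))^2\le\mathrm{OPT}_k(y)^2 .$$

*Proof.* Write $V=V_X$ and $\mathcal T=\mathcal T(X)$. The matrix $V^{1/2}R^*\mathcal T^{-1}RV^{1/2}$ is an orthogonal projection, so $R^*\mathcal T^{-1}R\preceq V^{-1}$. For every $e\in\mathbb C^N$,
$$\|M_X(e)\|_F^2=\sum_a\|\mathcal T^{-1/2}RD_{q_a}e\|^2\le\sum_a\sum_i\frac{|q_a(w_i)|^2|e_i|^2}{v_X(w_i)}=\|e\|^2 .$$
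Take $e=y-x$ with $x\in\mathcal R_k$ optimal. By (3), $M_X(y)$ is within Frobenius distance $\mathrm{OPT}_k(y)$ of a matrix of rank at most $k$. The Eckart–Young theorem finishes the proof. ∎

### 2.3 Balancing the singular values

For nonzero $X\succeq0$, define the positive definite matrix
$$\Phi(X)=\big(H^*\mathcal T(X)^{-1}H\big)^{-1}.$$
The map $\Phi$ is continuous and homogeneous of degree one. It preserves the order $\preceq$, since each of the two inversions reverses it. Moreover,
$$H\Phi(X)H^*\preceq\mathcal T(X),\tag{5}$$
because $\mathcal T(X)^{-1/2}H\Phi(X)H^*\mathcal T(X)^{-1/2}$ is an orthogonal projection.

**Algorithm.** Put $\Lambda=(s+1)/\beta$ and $m=\lceil\ln\Lambda/\ln(1+\varepsilon)\rceil$.

1. Set $Y_0=I$ and compute $Y_{j+1}=\Phi(Y_j)$ for $0\le j<m$.
2. Set $\theta=(\Lambda/\operatorname{tr}Y_m)^{1/m}$.
3. Return $X=\sum_{j=1}^m\theta^jY_j$.

**Lemma 3.** The output satisfies $\|M_X(y)\|_F^2\le(s+1)\theta\le(1+\varepsilon)\Gamma_s(y)$.

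*Proof.* By (4) and the choice of $\theta$,
$$\theta^m\mathcal T(Y_m)\succeq(s+1)I\succeq\mathcal T(Y_0).$$
Together with (5), this gives
$$HXH^*\preceq\theta\sum_{j=0}^{m-1}\theta^j\mathcal T(Y_j)\preceq\theta\sum_{j=1}^{m}\theta^j\mathcal T(Y_j)=\theta\,\mathcal T(X).$$
So every squared singular value of $M_X(y)$ is at most $\theta$. This proves the first inequality.

For the second, apply Brouwer's theorem to $Y\mapsto\Phi(Y)/\operatorname{tr}\Phi(Y)$ on the positive semidefinite matrices of trace one. It gives $X_*$ of trace one and $\rho>0$ with $\Phi(X_*)=\rho X_*$. In particular, $X_*\succ0$. Writing $X_*=Q_*Q_*^*$, we get
$$M_{X_*}(y)^*M_{X_*}(y)=Q_*^*\,\Phi(X_*)^{-1}Q_*=\rho^{-1}I .$$
By Lemma 2, $(s+1-k)/\rho\le\mathrm{OPT}_k(y)^2$ for every $k\le s$. That is, $(s+1)/\rho\le\Gamma_s(y)$.

Since $Y_0\succeq X_*$, monotonicity and homogeneity give $Y_m\succeq\rho^mX_*$. Hence $\operatorname{tr}Y_m\ge\rho^m$, and so $\theta\le\Lambda^{1/m}/\rho\le(1+\varepsilon)/\rho$. ∎

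The number of iterations does not depend on $y$.

### 2.4 Rounding

Fix the output $X=QQ^*$, with $Q$ a Cholesky factor. Write $v=v_X$, $V=V_X$ and $J=\|M_X(y)\|_F^2$. Put
$$E=VR^*\mathcal T(X)^{-1}H .$$
Then $RE=H$, so $D_qy-Eq\in\mathcal P$ for every $q$. Thus there is a polynomial $p_q$ of degree less than $s$ with
$$q(w_i)\,y_i-d_i\,p_q(w_i)=(Eq)_i\quad\text{for all }i.\tag{6}$$
Also $E^*V^{-1}E=H^*\mathcal T(X)^{-1}H$, which gives
$$\sum_i\sum_a\frac{|(Eq_a)_i|^2}{v(w_i)}=J.\tag{7}$$

**Proof of (a).** Define
$$x_i=d_i\,\frac{\sum_a\overline{q_a(w_i)}\,p_{q_a}(w_i)}{\sum_a|q_a(w_i)|^2}.$$
On the real line, the numerator is a polynomial of degree less than $2s$ and the denominator is one of degree at most $2s$. On the unit circle, the same holds after multiplying both by $w^s$. So $x\in\mathcal R_{2s}$. By (6) and Cauchy–Schwarz,
$$|y_i-x_i|^2=\frac{\big|\sum_a\overline{q_a(w_i)}(Eq_a)_i\big|^2}{v(w_i)^2}\le\frac{\sum_a|(Eq_a)_i|^2}{v(w_i)}.$$
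Summing and using (7) gives $\|y-x\|^2\le J$. Now apply Lemma 3.

**Proof of (b).** Draw a standard complex Gaussian vector $\xi\in\mathbb C^{s+1}$ and set $q=Q\xi$. Almost surely $q$ vanishes at no node. Put $x_i=d_ip_q(w_i)/q(w_i)$, so that $x\in\mathcal R_s$. By (6),
$$y_i-x_i=\frac{h_i}{g(w_i)},\qquad\text{where}\quad g(w)=\frac{q(w)}{\sqrt{v(w)}},\quad h_i=\frac{(Eq)_i}{\sqrt{v(w_i)}}.$$
Each $g(w)$ is a standard complex Gaussian, and $\sum_i\mathbb E|h_i|^2=J$ by (7).

Write $h_i=\alpha_ig(w_i)+h_i'$, with $h_i'$ centered and independent of $g(w_i)$. Since $|g(w_i)|^2$ is exponentially distributed, for $0<\tau<1$ we have
$$\mathbb E\big[|y_i-x_i|^2\,\mathbf 1_{|g(w_i)|\ge\tau}\big]\le|\alpha_i|^2+\mathbb E|h_i'|^2\int_{\tau^2}^\infty\frac{e^{-u}}u\,du\le\Big(1+2\ln\frac1\tau\Big)\mathbb E|h_i|^2.$$
Suppose that $\tau$ satisfies
$$\Pr\big[\min_i|g(w_i)|<\tau\big]\le1/8.\tag{8}$$
Then Markov's inequality gives $\|y-x\|^2\le8(1+2\ln(1/\tau))J$ with probability at least $3/4$. The best of four independent draws succeeds with probability above $0.99$.

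For arbitrary nodes, a union bound gives (8) with $\tau^2=1/(8N)$.

Now let $w$ range over the unit circle or over $[-1,1]$. We have $g(w)=\gamma(w)^{T}\xi$ for the unit vector
$$\gamma(w)=\big(q_a(w)/\sqrt{v(w)}\big)_a .$$
Each of its $2s+2$ real coordinates has the form $P/\sqrt v$, where $P$ is a real trigonometric (respectively, algebraic) polynomial of degree at most $s$. The derivative has the sign of $2P'v-Pv'$. Counting zeros, the coordinate has at most $4s$ monotone pieces, so its total variation is at most $8s$. Hence the curve $\gamma$ has length at most $16s(s+1)$.

Put $\nu=(20000(s+1)^3)^{-1}$ and $\tau=4\nu\sqrt{s+1}$. The curve has a $\nu$-net of at most $17(s+1)^2/\nu$ points. The probability that $|g|<2\tau$ at some net point is at most
$$4\tau^2\cdot17(s+1)^2/\nu=1088\,\nu\,(s+1)^3<1/16.$$
Also $\Pr[\|\xi\|>4\sqrt{s+1}]\le1/16$. Outside these two events, $|g|\ge\tau$ along the whole curve. So (8) holds with $\ln(1/\tau)=O(\log2s)$.

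Each step of the algorithm is linear algebra in dimension at most $N$, and $m=O(\varepsilon^{-1}(s\log(5/\Delta)+\log N))$. This proves Theorem 2. ∎

### 2.5 Exponential sums

Let $Z$ be the cyclic shift, $(Zx)_t=x_{t+1\bmod N}$, and let $R$ delete the last $s$ coordinates. Then $Rq(Z)x$ is the left side of (1).

Consider the orthonormal basis $(N^{-1/2}w^{t+1})_t$ indexed by the $N$th roots of unity $w$. In this basis $Z$ is diagonal with entries $w$, and the last coordinate vector $e_{N-1}$ has all coefficients equal to $N^{-1/2}$. Since
$$\ker R=\{p(Z)e_{N-1}:\deg p<s\},$$
this is the setting of §2.1 with $d_i=1$ and $\Delta=1/N$. By (2), the change of basis maps $\mathcal E_s$ onto $\mathcal R_s$, for every $s$.

For generic $q$, the kernel of $T_q$ is spanned by $s$ exponentials. Continuity of the kernel therefore gives the description of $\mathcal E_s$ in §1.

In the time domain, $H$ is the Hankel matrix $(y_{t+j})$, and $\mathcal T(X)$ is Toeplitz with half-bandwidth $s$. Banded Cholesky factorization evaluates $\Phi$ in $O(Ns^2)$ operations, and $m=O(\varepsilon^{-1}s\log N)$.

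Rounding supplies a denominator $q$, of degree at most $2s$ in (a) and at most $s$ in (b). Let $T_q$ be the recurrence matrix of the corresponding order. We output the orthogonal projection
$$x=y-T_q^*(T_qT_q^*)^{-1}T_qy.\tag{9}$$
This is at least as close to $y$ as the fit of §2.4, and it costs $O(Ns^2)$ operations. Theorem 1 follows. ∎

## 3. Proof of Theorem 3

We first recover a compressed approximation $\tilde y$ from few samples. We then run Theorem 1 on $\tilde y$ without expanding it.

A reduction to the discrete sparse Fourier transform also underlies [6]. The reduction here allows damping and has logarithmic dependence on the accuracy. The filter $h$ below is Ostrovskii's [15], and a multiscale cover is used there too.

### 3.1 Windowed exponential sums are sparse on the grid

For an integer $L\ge1$ and a multiple $n$ of $8$, define
$$W(t)=\Pr\big[\mathrm{Binomial}(3L,\sin^2(\pi t/n))>3L/2\big],\qquad 0\le t<n .$$
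This is a trigonometric polynomial of degree at most $3L$ in $2\pi t/n$, with values in $[0,1]$. By Hoeffding's inequality, $W\le2^{-L}$ outside $[n/8,7n/8]$, and $W\ge1-2^{-L}$ on the *core* $[3n/8,5n/8)$.

**Lemma 4.** Let $x\in\mathbb C^n$ be a limit of sums of $k$ exponentials. Then the pointwise product $Wx$ is within $3\cdot2^{-L}\|x\|$ of a vector with at most $CkL$ nonzero discrete Fourier coefficients.

*Proof.* We may assume $n\ge16L$. Put $m=\lfloor n/(8L)\rfloor\ge n/(16L)$. The segments $(x_t,\dots,x_{t+m-1})$, $0\le t\le n-m$, span a space of dimension at most $k$. Let $P$ be the orthogonal projection onto it, and set
$$h(z)=\frac1m\sum_{a,b=0}^{m-1}P_{ab}\,z^{b-a}.$$
On the unit circle $0\le h\le1$. The average of $h$ over the $n$th roots of unity is $(\operatorname{tr}P)/m\le k/m$. So the set $\Omega_c=\{j\in\mathbb Z_n:h(e^{2\pi ij/n})\ge c\}$ has at most $16kL/c$ elements.

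Let $Z$ be the cyclic shift on $\mathbb C^n$. Since $P$ fixes every segment, $(h(Z)x)_t=x_t$ for $m-1\le t\le n-m$. By induction, $x'=h(Z)^Lx$ agrees with $x$ for $L(m-1)\le t\le n-1-L(m-1)$. This range contains $[n/8,7n/8]$. As $\|x'\|\le\|x\|$, we get
$$\|W(x-x')\|\le2\cdot2^{-L}\|x\|.$$

Let $x''$ be $x'$ with its Fourier coefficients outside $\Omega_{1/2}$ set to zero. Then $\|x'-x''\|\le2^{-L}\|x\|$, so $Wx''$ is within the required distance of $Wx$. Its spectrum lies in $\Omega_{1/2}+[-3L,3L]$.

By Bernstein's inequality, $h$ changes by at most $2\pi m/n\le\pi/(4L)$ between adjacent roots of unity. With $r=\lfloor L/\pi\rfloor$, it follows that $\Omega_{1/2}+[-r,r]\subset\Omega_{1/4}$. Hence $O(1)$ translates of $\Omega_{1/4}$ cover the spectrum of $Wx''$. ∎

### 3.2 Proof of (i)

Let $\mathrm{tail}_K(u)$ be the distance from $u$ to the set of vectors with at most $K$ nonzero Fourier coefficients. We use the following result.

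**Sparse FFT [16].** *Let $n$ be a power of two, $u\in\mathbb C^n$ and $0<\eta<1$. A nonadaptive algorithm, running in time $O(K\log n\log(n/\eta))$, returns the nonzero Fourier coefficients of a vector $u'$. With probability at least $2/3$,*
$$\|u-u'\|\le C\,\mathrm{tail}_K(u)+\eta\|u\|.$$

Keeping only the $K$ largest coefficients changes this bound by a constant factor. To reduce the failure probability to $\gamma$, run the algorithm $O(\log(1/\gamma))$ times and keep the candidate with the least median distance to all candidates. If a majority of candidates lie within distance $\rho$ of $u$, the chosen one lies within $3\rho$.

For $b=2,4,8,\dots$ and $j\in\{4,5,6,7\}$ with $jb<N/2$, take the block
$$B=\big[(j-\tfrac32)b,\ (j+\tfrac52)b\big).$$
It lies in $[0,N)$, has length $4b$, and has core $[jb,(j+1)b)$. Add the mirror images of these blocks, with their windows and cores, under $t\mapsto N-1-t$. There are $O(\log N)$ blocks, and each index lies in $O(1)$ of them. The cores cover all indices except the first and last eight, which we read directly.

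Put $L=\lceil\log_2(C/\delta)\rceil$, $K=CkL$ and $\eta=2^{-L}$. On each block $B$, apply the amplified sparse FFT to $Wy_B$ and call the result $u_B$. If $|B|=O(K)$, use an ordinary FFT instead. With $O(\log\ell)$ repetitions, all blocks succeed with probability at least $0.99$.

Let $x^*\in\mathcal E_k$ be optimal. By Lemma 4,
$$\mathrm{tail}_K(Wy_B)\le\|y_B-x^*_B\|+3\eta\|x_B^*\|.$$
Since $W\ge1-\eta$ on the core,
$$\|y-u_B\|_{\mathrm{core}(B)}\le C\big(\|y_B-x^*_B\|+\eta\|x^*_B\|+\eta\|y_B\|\big).$$
Trim the cores to be disjoint and set $\tilde y=u_B$ on each. Squaring, summing over blocks and using $\|x^*\|\le2\|y\|$ gives the error bound in (i).

Each run reads $O(k\ell^3)$ entries, and there are $O(\ell\log\ell)$ runs. Evaluating $W$ costs $O(\ell)$ operations per entry. This proves (i).

### 3.3 Fitting compressed data

**Lemma 5.** Let $\mathcal T$ be a positive definite $n\times n$ Toeplitz matrix with half-bandwidth $s$. Suppose $[0,n)$ is divided into at most $D$ intervals. On each, let $u$ and $u'$ be given as combinations of at most $D$ exponentials. Then $u^*\mathcal T^{-1}u'$ can be computed in $\mathrm{poly}(s,D,\log n)$ operations.

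*Proof.* Let $\mathcal T_S$ be the principal submatrix on an interval $S$. Given a list of vectors on $S$, append the coordinate vectors of the first $s$ and last $s$ positions of $S$ (all positions if $S$ is short). Call the Gram matrix of this list with respect to $\mathcal T_S^{-1}$ its *table*.

Suppose $S$ is the union of adjacent intervals $S_1$ and $S_2$. Then $\mathcal T_S=A+UGU^*$, where $A=\mathcal T_{S_1}\oplus\mathcal T_{S_2}$. The columns of $U$ are the at most $2s$ coordinate vectors next to the cut, and $G$ holds the entries that cross the cut. Woodbury's identity reads
$$\mathcal T_S^{-1}=A^{-1}-A^{-1}U(I+GU^*A^{-1}U)^{-1}GU^*A^{-1}.$$
The middle inverse exists because $\det(I+GU^*A^{-1}U)=\det\mathcal T_S/\det A$.

So a table for $S$ can be computed from tables for $S_1$ and $S_2$ in $\mathrm{poly}(s,D)$ operations, provided its vectors restrict to known combinations of the vectors listed for $S_1$ and $S_2$.

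For a fixed list of exponentials, normalized at the left endpoint, the table depends only on the length of the interval. Binary doubling therefore computes it in $O(\log n)$ merges. Do this on each given interval, then merge the intervals from left to right with the list $(u,u')$. ∎

The vector $\tilde y$ has $O(\log N)$ pieces, each with at most $K$ exponentials. The columns of $H(\tilde y)$ are shifts of $\tilde y$. By Lemma 5 we can therefore do each of the following in time $\mathrm{poly}(k,\ell)$:

- compute $H^*H$, and so find a kernel vector of $H$ if there is one;
- evaluate $\Phi$;
- compute the residual norm of the projection (9), and any one of its entries.

For the last item, note that each column of $T_q$ has $O(k)$ nonzero entries, which we treat as one-point intervals.

Thus Theorem 1, with $s=2k$ or $s=k$, runs on $\tilde y$ in time $\mathrm{poly}(k,\ell)$. Finally,
$$\mathrm{OPT}_k(\tilde y)\le\mathrm{OPT}_k(y)+\|y-\tilde y\|.$$
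Running (i) with $\delta/(Ck)$ in place of $\delta$ and applying the triangle inequality proves (ii) and (iii). ∎

## 4. Proof of Theorem 4

We sample on a fine grid and apply Theorem 3. We then remove the components that could behave badly between grid points.

**Lemma 6.** If $\prod_{j=1}^r(\frac d{dt}-\lambda_j)h=0$ on an interval $S$, then
$$\|h'\|_{L^2(S)}\le Cr^2\Big(|S|^{-1}+\sum_j|\lambda_j|\Big)\|h\|_{L^2(S)}.$$

*Proof.* By subdividing and rescaling, assume $S=[0,1]$ and $\sum_j|\lambda_j|\le1$. Let $\mathcal J$ denote integration from $0$, which is a contraction on $L^2[0,1]$. Put $P=\prod_j(1-\lambda_j\mathcal J)h$. Then $P^{(r)}=0$, so $P$ is a polynomial of degree less than $r$. Expanding the product shows that $\|P-h\|$ and $\|P'-h'\|$ are both at most $(e-1)\|h\|$. Now apply the $L^2$ Markov inequality $\|P'\|\le Cr^2\|P\|$ [19]. ∎

**Parameters.** Lemma 6 gives $\|x'\|\le G\|x\|$ with $G=Ck^3F$. Let $r\in\{4k,k\}$ be the target order, and let $\alpha=1$ or $\alpha=\sqrt{k\log2k}$ respectively. For a small absolute constant $c>0$, set
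$$\epsilon_0=c/k^3,\qquad m=\lceil8r/\epsilon_0\rceil,\qquad b=r(m+1),\qquad N=\lceil CbG^2/\delta^2\rceil .$$
Note that $\log N=O(\log(kF/\delta))$.

**Sampling.** Draw $u$ uniformly from $[0,1]$ and put $x_0(t)=x((t+u)/N)$. Apply Theorem 3 to the vector $(y((t+u)/N))_{0\le t<N}$.

The sampled noise has expected squared norm $N\|g\|^2$. So its squared norm is at most $20N\|g\|^2$ with probability at least $0.95$. Also
$$\|x_0\|_{\ell^2}\le\sqrt N\,(\|x\|+\|x'\|/N)\le2\sqrt N\|x\|.$$
With probability at least $0.9$ we therefore obtain $z\in\mathcal E_r$ with
$$\|z-x_0\|_{\ell^2}\le\sqrt N\,\eta,\qquad \eta=C(\alpha\|g\|+\delta\|x\|).$$

**Removing fast components.** For $r\le t<N-r$, the signal $z$ is a discrete exponential polynomial. Its bases $\zeta$ are the nonzero roots of its recurrence. Call $\zeta$ *fast* if $|\zeta-1|>\epsilon_0$.

For a fast root with $|\zeta|\le1$, let $A(w)=m^{-1}\sum_{j=0}^{m-1}w^j$. If $|\zeta|>1$, use $w^{-j}$ in place of $w^j$. In both cases $|A(\zeta)|\le4/(m\epsilon_0)\le1/(2r)$. Put
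$$a_\zeta(w)=\frac{A(w)-A(\zeta)}{1-A(\zeta)},$$
and let $a$ be the product of the $a_\zeta$ over all fast roots, with multiplicity. Then $a(1)=1$, the exponents of $a$ lie in $[-rm,rm]$, and its coefficients have $\ell^1$ norm at most $\big(\frac{2r+1}{2r-1}\big)^r\le3$.

Let $S=[b,N-1-b]$. At the integers of $S$, the filtered signal $a(Z)z$ has no fast components. Using principal logarithms of the remaining bases, extend it to an exponential polynomial $f_0$ of a real variable. It has order at most $r$ and exponents of modulus at most $2\epsilon_0$.

Write $f_0-x_0=a(Z)(z-x_0)+(a(Z)x_0-x_0)$ at these integers. Since $\|x_0'\|_{L^2}\le N^{-1/2}G\|x\|$,
$$\|f_0-x_0\|_{\ell^2(S)}\le3\sqrt N\eta+3b\|x_0'\|_{L^2}\le C\sqrt N\eta .$$

**From the grid to the interval.** The function $h=f_0-x_0$ has order at most $5k$ and exponents of modulus at most $2\epsilon_0$. For small $c$, Lemma 6 gives $\|h'\|_{L^2(S)}\le\frac12\|h\|_{L^2(S)}$. Comparing $h$ with its value at the left end of each unit cell gives
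$$\|h\|_{L^2(S)}\le\|h\|_{\ell^2(S)}+\|h'\|_{L^2(S)}.$$
Hence $\|h\|_{L^2(S)}\le C\sqrt N\eta$.

Output $f(t)=f_0(b+t|S|)$, which has order at most $r$. Put $\phi(t)=(b+u+t|S|)/N$. Since $|S|\ge N/2$, we have $\|f-x\circ\phi\|_{L^2[0,1]}\le C\eta$. Finally, $|\phi(t)-t|\le(b+1)/N$, so
$$|x(\phi(t))-x(t)|\le\sqrt{(b+1)/N}\;\|x'\|\le\delta\|x\| .$$
Thus $\|f-x\|\le C(\alpha\|g\|+\delta\|x\|)$. Replacing $\delta$ by $\delta/C$ gives the stated bound. Once the recurrence is factored, computing $f$ takes $\mathrm{poly}(k)$ operations. ∎
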